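# Coagulation of droplets carried by a common random flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ balls that are transported by one smooth incompressible random flow, have no individual noise, and merge on contact. In a dilute limit, their mass distribution converges for all times to the solution of Smoluchowski's equation with kernel $\kappa(m^{1/d}+n^{1/d})^d$. The constant $\kappa$ is an escape rate of the linearized flow. The result covers the stochastic Navier–Stokes equations in dimension two, their hyperviscous version in dimension three, and smooth Kraichnan flows. For the Navier–Stokes flows, $\kappa$ is strictly smaller than the value given by the Saffman–Turner formula. For Kraichnan flows it is explicit.

## 1. Introduction

We derive a kinetic equation for $N$ droplets on the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$, whose centers move according to

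$$
\frac{d}{dt}X_i(t)=u(t,X_i(t)),\qquad i=1,\dots,N. \tag{1}
$$

Here $u$ is a random divergence-free field, regular in space and stationary in time, possibly white in time. Its flow $\Phi_t$ will be required to satisfy Hypothesis 1 of Section 2.1. A droplet has an integer mass $m$ and is a ball of radius $\varepsilon m^{1/d}$. When two droplets touch, the heavier one absorbs the lighter one and keeps its own center.

The classical setting for coagulation, going back to Smoluchowski [14], replaces (1) by

$$
dX_i(t)=dW^i_t,\qquad i=1,\dots,N, \tag{2}
$$

with independent Brownian motions. In both settings one expects the concentrations $c_m$ of the different masses to solve

$$
\dot c_m=\frac12\sum_{n<m}K(n,m-n)\,c_nc_{m-n}-c_m\sum_{n\ge1}K(m,n)\,c_n \tag{3}
$$

for a suitable kernel $K$. For models based on (2), equations of this type were derived by Lang and Nguyen [9], Norris [11], and Hammond and Rezakhanlou [7]. Flandoli and Huang [5] added a common noise to the independent ones. Nota and Velázquez [12] treated one particle growing among fixed obstacles.

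Model (1) is the one relevant to cloud droplets and flocs that are smaller than the smallest eddies of a turbulent fluid and too large for Brownian motion to matter. It differs from (2) in that no droplet has randomness of its own. Two close droplets feel almost the same velocity, and only the local strain can bring them together. Saffman and Turner [13] computed the flux of pairs into the contact sphere and proposed

$$
K(m,n)=\kappa_{ST}\,(m^{1/d}+n^{1/d})^d,\qquad 
\kappa_{ST}=\mathbb E\int_{\mathbb T^d}\int_{\mathbb S^{d-1}}\big(e\cdot\nabla u(0,x)e\big)_+\,de\,dx. \tag{4}
$$

It was later observed in the physics literature [1, 4] that this flux also counts pairs that have touched before. To our knowledge, (3) has not been derived from (1), with this or any other constant.

We assume that the initial positions and masses $(x_i,m_i^0)$ are i.i.d. and independent of the flow. The law of $x_i$ has a density bounded by a constant $\rho_*$, and $m_i^0$ has a finite exponential moment. We work in the regime

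$$
N\to\infty,\qquad \varepsilon\to0,\qquad \phi\log(1/\varepsilon)\to0,\qquad\text{where }\phi=N\varepsilon^d. \tag{5}
$$

The parameter $\phi$ is proportional to the volume fraction. The last condition says that the mixing time $\log(1/\varepsilon)$ is much shorter than the coagulation time $1/\phi$. Set

$$
c^N_m(t)=\frac1N\#\{\text{droplets of mass }m\text{ at time }t/\phi\},
$$

$$
S(t)=\frac1d\,\mathbb E\int_{\mathbb T^d}\int_{\mathbb S^{d-1}}\max_{0\le s\le t}|D\Phi_s(x)e|^{-d}\,de\,dx. \tag{6}
$$

In polar coordinates, $S(t)$ is the mean volume of the set of vectors that the linearized flow brings into the unit ball by time $t$. Our main result is the following.

**Theorem 1.** *Assume Hypothesis 1 and (5). The limit $\kappa=\lim_{t\to\infty}S(t)/t$ exists and lies in $(0,\infty)$. Let $c$ be the mass-conserving solution of (3) with*

$$
K(m,n)=\kappa\,(m^{1/d}+n^{1/d})^d,\qquad c_m(0)=\mathbb P(m_1^0=m).
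$$

*Then, for every $T>0$,*

$$
\sup_{t\le T}\sum_{m\ge1}m\,|c^N_m(t)-c_m(t)|\to0\quad\text{in probability}.
$$

*Moreover, for $t>0$, $m\ge1$ and $\psi\in C(\mathbb T^d)$, the sum of $N^{-1}\psi(X_i(t/\phi))$ over the droplets of mass $m$ converges in probability to $c_m(t)\int\psi$.*

Thus the limit is deterministic and spatially homogeneous, although all droplets share the same noise and need not start uniformly distributed. The next two theorems identify $\kappa$.

**Theorem 2.** *Let $u$ be the stationary Navier–Stokes field of Example 5. Then Hypothesis 1 holds,*

$$
\kappa=\mathbb E\int_{\mathbb T^d}\int_{\mathbb S^{d-1}}\big(e\cdot\nabla u(0,x)e\big)_+\,\mathbf 1\big\{|D\Phi_t(x)e|>1\ \text{for all }t>0\big\}\,de\,dx, \tag{7}
$$

*and $0<\kappa<\kappa_{ST}$.*

For these flows, therefore, the Saffman–Turner kernel has the correct dependence on the masses, but its constant is too large.

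**Theorem 3.** *Let $\Phi$ be the smooth Kraichnan flow of Example 6, with top Lyapunov exponent $\lambda$. Then Hypothesis 1 holds and $\kappa=|\mathbb S^{d-1}|\,\lambda$.*

This value agrees with the two-particle computations for rapidly fluctuating strain in [1, 4].

The proof conditions in two ways. Given the whole flow, the centers are independent at all times, which bounds the number of unlikely configurations. Given the past, a pair forgets its position in a time of order $\log(1/\varepsilon)$, which gives the exact collision rate. For the Navier–Stokes equations, this loss of memory is a theorem of Bedrossian, Blumenthal and Punshon-Smith [3]. Neither argument controls very heavy droplets, and a separate counting estimate shows that they cannot take up a positive fraction of the mass.

Three questions remain open:

1. other merging rules, such as placing the new droplet at the center of mass;
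2. the regime where $\phi\to0$ but $\phi\log(1/\varepsilon)\not\to0$;
3. droplets with inertia or hydrodynamic interactions.

Section 2 contains the assumptions and the examples. Section 3 studies the constant $\kappa$ and proves Theorems 2 and 3. Section 4 proves the convergence. The facts needed about equation (3) are in the Appendix.

## 2. Setting of the problem

### 2.1. Assumptions on the flow

Let $(\Omega,\mathcal F,\mathbb P)$ carry measure-preserving shifts $(\theta_t)_{t\in\mathbb R}$ and a filtration $\mathcal F_t=\theta_t^{-1}\mathcal F_0$. Let $\Phi_{s,t}$, $s\le t$, be a flow of volume-preserving $C^1$ diffeomorphisms of $\mathbb T^d$. We assume that $\Phi_{s,t}$ is $\mathcal F_t$-measurable, is continuous in $(s,t)$ for the $C^1$ topology, and satisfies $\Phi_{s,t}\circ\theta_h=\Phi_{s+h,t+h}$. We write $\Phi_t=\Phi_{0,t}$.

Call $[s,t)$ a *step* if $\|D\Phi_{s,r}\|_\infty\le2$ and $\|(D\Phi_{s,r})^{-1}\|_\infty\le2$ for all $r\in[s,t]$. Cut each interval $[k,k+1)$, from left to right, into maximal steps, and let $\Lambda_k=\Lambda_0\circ\theta_k$ be their number. Between any two times of $[k,k+1]$, the distance of two trajectories changes by a factor at most $4^{\Lambda_k}$.

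Put $Z^{x,y}_t=(\Phi_tx,\Phi_ty)$. Let $\pi$ be the law of the path $Z^{x,y}$ when $(x,y)$ is uniform and independent of the flow. This law is invariant under time shifts.

**Hypothesis 1.** There are $C,\gamma>0$ and $p\in(0,1]$ such that the following hold.

(i) The shift $\theta_1$ is ergodic, and $\mathbb E\Lambda_0^2<\infty$.

(ii) For every measurable functional $\Psi$ with $|\Psi|\le1$ and every $t\ge0$,

$$
\mathbb E\iint\Big|\mathbb E\big[\Psi(Z^{x,y}_{t+\cdot})\,\big|\,\mathcal F_0\big]-\pi(\Psi)\Big|\,dx\,dy\le Ce^{-\gamma t}.
$$

(iii) There is an event $G$ with $\mathbb P(G)>0$ such that, for $x\ne y$ and $k\in\mathbb N$,

$$
\mathbb E\big[(\mathbf 1_G\circ\theta_k)\,|\Phi_kx-\Phi_ky|^{-p}\big]\le C\big(1+e^{-\gamma k}|x-y|^{-p}\big).
$$

We denote by $\omega_d$ the volume of the unit ball.

**Lemma 4.** *Let $I\subset[0,\infty)$ be a union of $b$ steps. For every $x$ and $a>0$,*

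$$
\big|\{y:\ |\Phi_tx-\Phi_ty|\le a\text{ for some }t\in I\}\big|\le\omega_d(2a)^d\,b.
$$

*Proof.* If the distance is at most $a$ during a step, it is at most $2a$ at the beginning of that step. The flow preserves volume. ∎

### 2.2. Examples

**Example 5 (Navier–Stokes).** Let $d=2$ or $3$, and consider mean-zero solutions of

$$
du+\big(u\cdot\nabla u+\nabla P-\nu\Delta u+\nu'\Delta^2u\big)\,dt=(-\Delta)^{-\alpha/2}\,dW,\qquad \operatorname{div}u=0.
$$

Here $W$ is a cylindrical Wiener process on mean-zero divergence-free fields, $\alpha>10$ and $\nu>0$. We take $\nu'=0$ if $d=2$ and $\nu'>0$ if $d=3$.

We use the following results from [3] (Theorem 1.4 there, and the Lyapunov function constructed in its Section 2). The equation defines a Markov process in $H^\sigma$, and we may fix $\sigma>d/2+5$. It has a unique stationary law $\mu$, with finite moments. Let $P_t^{(2)}$ be the semigroup of $(u(t),\Phi_tx,\Phi_ty)$, $x\ne y$. For small $p>0$ there are $C,\gamma>0$ and a function $\mathcal V(u,x,y)\ge1$ such that

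$$
P^{(2)}_t\mathcal V\le Ce^{-\gamma t}\mathcal V+C,\qquad
\Big|P^{(2)}_tf-\int f\,d\mu\,dx\,dy\Big|\le Ce^{-\gamma t}\,\mathcal V\,\|f\|_\infty
$$

for all bounded measurable $f$. Moreover $\mathcal V\le V(u)|x-y|^{-p}$ with $V\in L^1(\mu)$, and $\mathcal V\ge c_R|x-y|^{-p}$ with $c_R>0$ when $\|u\|_{H^\sigma}\le R$.

Let $u$ be the stationary solution. The second estimate gives ergodicity and, by the Markov property, (ii). The first gives (iii), with $G=\{\|u(0)\|_{H^\sigma}\le R\}$ and $R$ large. Finally, $\Lambda_0\le1+(\log2)^{-1}\int_0^1\|\nabla u\|_\infty\,dt$, which gives (i).

**Example 6 (Kraichnan).** Let $\Phi$ be the flow of $dX=\sum_j\sigma_j(X)\circ dB^j$, with finitely many smooth divergence-free fields $\sigma_j$; see [8]. Assume that the vectors $(\sigma_j(x),\sigma_j(y))$ span $\mathbb R^{2d}$ for $x\ne y$. Assume also that $\sum_j\sigma_j(x)\otimes\sigma_j(y)=Q(x-y)$, where $Q$ is even and, for some $\lambda>0$,

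$$
Q(0)-Q(z)=\frac{\lambda}{d(d-1)}\big((d+1)|z|^2\,\mathrm{Id}-2z\otimes z\big)+O(|z|^4). \tag{8}
$$

For instance, one can use the Fourier modes with $0<|k|_\infty\le2$, with positive cubically symmetric weights that satisfy the single linear condition for isotropy in (8).

The durations of successive maximal steps are i.i.d. and positive, so $\Lambda_0$ has exponential tails, and (i) holds. The difference $z=\Phi_tx-\Phi_ty$ has generator $\mathcal L=\sum_{i,j}(Q(0)-Q(z))_{ij}\partial_i\partial_j$. By (8),

$$
\mathcal L|z|^{-1}=-\frac{(d-1)\lambda}{d}|z|^{-1}+O(|z|).
$$

Hence a smooth positive function equal to $|z|^{-1}$ near the origin is a Lyapunov function, as in [2]. This gives (iii) with $p=1$ and $G=\Omega$. The two-point motion is elliptic on the connected set $\{x\ne y\}$, so Harris' theorem [6] gives (ii).

### 2.3. Some definitions

Put $X_i(t)=\Phi_tx_i$ for all $t\ge0$, even after droplet $i$ has been absorbed. Let $m_i(t)$ be its mass, with $m_i(t)=0$ after absorption. Two droplets merge as soon as

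$$
|X_i-X_j|\le\varepsilon\big(m_i^{1/d}+m_j^{1/d}\big).
$$

If their masses are equal, the smaller label survives. If several pairs satisfy the condition at the same instant, they are treated one at a time, in lexicographic order, until none is left. This applies also at time zero and to overlaps created by a merger. Masses are right-continuous.

Let $\mathcal G_t$ be generated by $\mathcal F_t$ and the initial data. Write $\bar m=\mathbb Em_1^0$ and $\bar m_N=N^{-1}\sum_im_i^0$, so that $\sum_mmc_m^N(t)=\bar m_N$ for all $t$. Since the flow preserves volume, we have:

> (D) Given the whole flow, the points $X_1(t),\dots,X_N(t)$ are independent, with densities bounded by $\rho_*$.

Finally, let $NJ_{m,n}(t)$ be the number of ordered pairs $(i,j)$ that merge by time $t/\phi$ and have masses $(m,n)$ just before merging. If $c^{N,\mathrm{in}}$ is the empirical law of the $m_i^0$, then

$$
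c^N_m(t)=c_m^{N,\mathrm{in}}+\frac12\sum_{n<m}J_{n,m-n}(t)-\sum_{n\ge1}J_{m,n}(t). \tag{9}
$$

## 3. The collision rate

### 3.1. First and last contacts

For $a>0$, let $H_k^a$ be the set of pair paths whose two points are at distance at most $a$ at some time in $[k,k+1)$. Set

$$
S^a(n)=\pi(H_0^a\cup\dots\cup H_{n-1}^a),\qquad q^a(n)=S^a(n+1)-S^a(n).
$$

As in the Kesten–Spitzer–Whitman argument for the Wiener sausage [15], stationarity gives two expressions for the increment:

$$
q^a(n)=\pi\Big(H_n^a\setminus\bigcup_{0\le k<n}H_k^a\Big)=\pi\Big(H_0^a\setminus\bigcup_{0<k\le n}H_k^a\Big). \tag{10}
$$

**Proposition 7.** *The limit $\kappa=\lim S(t)/t$ exists and lies in $(0,\infty)$. If $L=L(a)\to\infty$ and $L=O(\log(1/a))$ as $a\to0$, then $a^{-d}q^a(L)\to\kappa$.*

We first show that a pair rarely returns after a long separation.

**Lemma 8.** *For every $A>0$,*

$$
\lim_{n\to\infty}\limsup_{a\to0}\ a^{-d}\,\pi\Big(H_0^a\cap\bigcup_{n\le k\le A\log(1/a)}H_k^a\Big)=0.
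$$

*Proof.* Let $\gamma'=\min(\gamma/2,1/(4A))$, and let $k^*$ be the first integer larger than $k$ with $\mathbf 1_G\circ\theta_{k^*}=1$. By the ergodic theorem, almost surely $k^*/k\to1$ and $(\Lambda_k+\dots+\Lambda_{k^*-1})/k\to0$. Let $\Omega_n$ be the event that $4^{\Lambda_0}\le n$ and that, for all $k\ge n$,

$$
k^*\le2k,\qquad 4^{\Lambda_k+\dots+\Lambda_{k^*-1}}\le e^{\gamma'k}.
$$

Then $\mathbb P(\Omega_n)\to1$. By Lemma 4, the complement of $\Omega_n$ contributes at most $C\,\mathbb E[\Lambda_0;\Omega_n^c]$, which tends to zero.

On $\Omega_n$, the event $H_0^a$ forces $|x-y|\le na$. The event $H_k^a$ forces the existence of an integer $l\in[n,2A\log(1/a)]$ with $\mathbf 1_G\circ\theta_l=1$ and $|\Phi_lx-\Phi_ly|\le ae^{\gamma'l}$. By (iii) and Markov's inequality, for given $x,y,l$ this has probability at most

$$
Ca^pe^{p\gamma'l}\big(1+e^{-\gamma l}|x-y|^{-p}\big)\le Ca^{p/2}+Ce^{-\gamma l/2}\big(a/|x-y|\big)^p.
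$$

Integrate over $|x-y|\le na$, sum over $l$ and divide by $a^d$. The result is at most

$$
Cn^d\big(Aa^{p/2}\log(1/a)+e^{-\gamma n/2}\big),
$$

and the lemma follows. ∎

*Proof of Proposition 7.* Fix $n$ and substitute $y=x+az$. A contact before time $n$ forces $|z|\le4^{\Lambda_0+\dots+\Lambda_{n-1}}$. Moreover,

$$
a^{-1}|\Phi_t(x+az)-\Phi_tx|\to|D\Phi_t(x)z|
$$

uniformly for $t\le n$ and bounded $z$. By homogeneity, the set $\{z:\min_{t\le n}|D\Phi_t(x)z|=1\}$ is Lebesgue-null. Lemma 4 provides an integrable bound for the rescaled volumes, so $a^{-d}S^a(n)\to S(n)<\infty$.

By (10), $q^a(n)$ is nonincreasing in $n$. Hence $S(n+1)-S(n)$ decreases to a finite limit $\kappa$, and $S(t)/t\to\kappa$ because $S$ is monotone. For $n\le L$, (10) also gives

$$
0\le q^a(n)-q^a(L)\le\pi\Big(H_0^a\cap\bigcup_{n<k\le L}H_k^a\Big).
$$

Let $a\to0$ and then $n\to\infty$. By Lemma 8, $a^{-d}q^a(L)\to\kappa$.

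For positivity, take $L=\lfloor\log(1/a)\rfloor$. Decomposing according to the last $k\le n+L$ for which $H^a_k$ occurs, we get, for small $a$,

$$
\omega_da^d\le\pi(H_0^a)\le n\,q^a(L)+\pi\Big(H_0^a\cap\bigcup_{n\le k\le n+L}H_k^a\Big).
$$

For large $n$, Lemma 8 yields $\kappa\ge\omega_d/(2n)$. ∎

### 3.2. The constant in the examples

*Proof of Theorem 2.* Hypothesis 1 was checked in Example 5. Write $M_s=D\Phi_s(x)$ and $f(s)=|M_se|^{-d}$, which is a $C^1$ function. Differentiating the Lipschitz function $s\mapsto\max_{[s,t]}f$ gives

$$
\max_{[0,t]}f=f(t)+\int_0^t(-f'(s))_+\,\mathbf 1\{f(r)<f(s)\text{ for all }r\in(s,t]\}\,ds.
$$

With $e_s=M_se/|M_se|$ we have

$$
-f'(s)=d\,|M_se|^{-d}\;e_s\cdot\nabla u(s,\Phi_sx)e_s.
$$

Since $\det M_s=1$, the map $e\mapsto e_s$ has Jacobian $|M_se|^{-d}$ on the sphere. We change variables to $e_s$ and $\Phi_sx$ in (6) and use stationarity. This gives

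$$
S(t)=\omega_d+\int_0^t\kappa(\tau)\,d\tau,
$$

where $\kappa(\tau)$ is the right-hand side of (7) with the condition imposed only for times in $(0,\tau]$. Letting $t\to\infty$ proves (7).

It remains to prove $\kappa<\kappa_{ST}$. The pairs $(u(0),x)$ for which the quadratic form $y(e)=e\cdot\nabla u(0,x)e$ is not identically zero have positive $\mu\otimes dx$ measure. Fix such a pair. The form is trace-free, so it takes both signs, and $\{0<y<\delta_0\}$ is a nonempty open subset of the sphere for every $\delta_0>0$.

By Itô's formula,

$$
Y_t=\frac{d}{dt}\log|M_te|=e_t\cdot\nabla u(t,\Phi_tx)e_t
$$

is a continuous semimartingale. Since $\sigma>d/2+5$, its drift is locally bounded, uniformly in $e$. Its quadratic variation grows at a rate that is a continuous function of $(\Phi_tx,e_t)$. This function is strictly positive, because all Fourier modes are forced.

Take any convergent sequence of directions $e$ with $\delta=y(e)\downarrow0$. Then $\delta^{-1}Y_{\delta^2t}$ converges in law to $1+\varsigma B_t$, where $\varsigma>0$ and $B$ is a Brownian motion. Therefore $\delta^{-3}\log|M_{\delta^2}e|$ converges in law to $1+\varsigma\int_0^1B_t\,dt$, which is negative with positive probability.

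By compactness of the sphere, there is $\delta_0>0$ such that, whenever $0<y(e)<\delta_0$, the indicator in (7) vanishes with positive conditional probability. Comparing (7) with (4) gives $\kappa<\kappa_{ST}$. ∎

*Proof of Theorem 3.* Hypothesis 1 was checked in Example 6. By (8) and Itô's formula, $\log|D\Phi_t(x)e|$ is a Brownian motion with drift $\lambda$ and variance $2\lambda/d$ per unit time. Thus $\mathcal E_t=|D\Phi_t(x)e|^{-d}$ is an exponential martingale.

Its running maximum $\mathcal E^*$ satisfies $d\mathcal E^*=\mathcal E\,d\log\mathcal E^*$. Hence

$$
\mathbb E\mathcal E_t^*=1+\mathbb E[\mathcal E_t\log\mathcal E_t^*].
$$

Under the measure with density $\mathcal E_t$, the process $\log\mathcal E$ is a Brownian motion with drift $+d\lambda$. It follows that $\mathbb E\mathcal E^*_t/t\to d\lambda$, and (6) gives $\kappa=|\mathbb S^{d-1}|\lambda$. ∎

## 4. Convergence to the Smoluchowski equation

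Fix $T>0$ and set

$$
k_*=\lceil T/\phi\rceil,\qquad L=\lceil(3d/\gamma)\log(1/\varepsilon)\rceil.
$$

Then $e^{-\gamma L}\le\varepsilon^{3d}$ and $\phi L\to0$. Also $\phi\log N\to0$, because $N\le\varepsilon^{-d}$ for large $N$.

The symbol $o_P(1)$ denotes a term that tends to zero in probability, uniformly in $t\le T$, when all mass parameters are fixed. We write $H^a_{ij,k}$ for the event that the path $(X_i,X_j)$ belongs to $H_k^a$.

### 4.1. Mergers of bounded masses

Let

$$
U_M(t)=\sum_{m\le M}\sum_{n>M}J_{m,n}(t).
$$

Thus $NU_M(t)$ counts the absorptions of a droplet of mass at most $M$ by one of mass larger than $M$.

**Proposition 9.** *For fixed $m,n$ and $M$,*

$$
J_{m,n}(t)\le K(m,n)\int_0^tc^N_mc^N_n\,ds+o_P(1), \tag{11}
$$

$$
\sum_{m,n\le M}\Big|J_{m,n}(t)-K(m,n)\int_0^tc^N_mc^N_n\,ds\Big|\le6U_M(t)+o_P(1). \tag{12}
$$

We compare mergers with events that can be predicted from the past. Given $m,n$, let $a=\varepsilon(m^{1/d}+n^{1/d})$ and

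$$
F_{ij,k}=H^a_{ij,k}\setminus\bigcup_{k-L\le k'<k}H^a_{ij,k'}.
$$

For $i\ne j$ and $2L\le k\le k_*$, call $(i,j,k)$ a *predicted triple of type $(m,n)$* if $F_{ij,k}$ occurs and

$$
m_i(k-2L)=m,\qquad m_j(k-2L)=n.
$$

Let $NY_k$ be the number of such triples with third entry $k$. For given $i,j$, two values of $k$ for which $F_{ij,k}$ occurs differ by more than $L$.

**Lemma 10.** $\displaystyle\sum_{2L\le k\le t/\phi}Y_k=K(m,n)\int_0^tc_m^Nc_n^N\,ds+o_P(1).$

*Proof.* Let $\bar Y_k=\mathbb E[Y_k\mid\mathcal G_{k-2L}]$. The event $F_{ij,k}$ depends on the pair path from time $k-L$ on, and by (10) its $\pi$-probability is $q^a(L)$. Hypothesis 1(ii), shifted to time $k-2L$, and (D) give

$$
\bar Y_k=q^a(L)\big(Nc_m^Nc_n^N-\mathbf 1_{m=n}c_m^N\big)\big(\phi(k-2L)\big)+r_k,
$$

where $|r_k|\le N$ and $\mathbb E|r_k|\le CN\varepsilon^{3d}$.

By Proposition 7, $Nq^a(L)=\phi\,(K(m,n)+o(1))$. There are fewer than $N$ mergers, so each $c_m^N$ has total variation at most $2$. Since $\phi L\to0$ and $\sum_k\mathbb E|r_k|\le C\varepsilon^{2d}$, the statement holds with $\bar Y_k$ in place of $Y_k$. We also obtain

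$$
\mathbb E\bar Y_k^2\le C\phi^2+2N\,\mathbb E|r_k|\le C\phi^2.
$$

The variables $Y_k-\bar Y_k$ and $Y_{k'}-\bar Y_{k'}$ are orthogonal when $|k-k'|>2L$. For the remaining indices, their product is at most $Y_kY_{k'}+\bar Y_k\bar Y_{k'}$.

Expand $Y_kY_{k'}$ as a sum over two pairs of labels. If the two unordered pairs are different, then (D), Lemma 4 and $\mathbb E\Lambda_0^2<\infty$ bound their joint probability by $C\varepsilon^{2d}$. These terms contribute at most $C\phi^2$. If the pairs coincide, at most three values of $k'$ contribute for each $k$, and their total contribution is at most $C\varepsilon^d$. Hence, for each $t\le T$,

$$
\mathbb E\Big|\sum_{2L\le k\le t/\phi}(Y_k-\bar Y_k)\Big|^2\le Ck_*(L\phi^2+\varepsilon^d)\le C(\phi L+N^{-1})\to0.
$$

The convergence is uniform in $t$, because the sum in the statement is monotone and the integral is uniformly Lipschitz. ∎

*Proof of Proposition 9.* We may assume $m,n\le M$. Let $a_M=2\varepsilon M^{1/d}$.

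*Step 1: exceptional triples.* Consider a triple $(i,j,k)$ with $i\ne j$, $0\le k\le k_*$, for which $H^{a_M}_{ij,k}$ occurs. Call it *exceptional* if either

- $k\le2L$, or
- $H^{a_M}_{ih,k'}$ or $H^{a_M}_{jh,k'}$ occurs for some third label $h$ and some $k'\ge0$ with $|k-k'|\le2L+1$.

By (D) and Lemma 4, the expected number of exceptional triples is at most

$$
C\big(N^2\varepsilon^dL+N^3\varepsilon^{2d}k_*L\big)\le CN\phi L=o(N).
$$

We also call exceptional a predicted triple whose two points come within distance $a$ during $[k-2L,k-L)$. By (D), (10) and Proposition 7, the expected number of these is at most

$$
\rho_*^2N^2(k_*+1)\big(q^a(L)-q^a(2L)\big)=o(N).
$$

*Step 2: mergers are predicted.* Suppose that $i$ and $j$ merge with masses $(m,n)$ at a time $\tau\in[k,k+1)$, and that $(i,j,k)$ is not exceptional. Neither droplet has absorbed a third one since time $k-2L$, because both masses in such a merger would be at most $M$. So their masses at time $k-2L$ were $(m,n)$. They did not touch in $[k-2L,\tau)$, since they would then have merged earlier. Hence $(i,j,k)$ is predicted, and Lemma 10 gives (11).

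*Step 3: predicted triples merge.* Let $(i,j,k)$ be predicted of type $(m,n)$ and not exceptional, with $k\le t/\phi-1$. After time $k-2L$, the two points first come within distance $a$ at some $\tau\in[k,k+1)$. They merge at that time with masses $(m,n)$, unless one of them has first merged with a third droplet.

Consider the first such merger. The third droplet has mass larger than $M$, since otherwise the triple would be exceptional. This merger is therefore an absorption counted by $U_M(t)$, and we charge the triple to it.

Suppose that several triples $(i,j,k)$ are charged to the same absorption of $i$. Their values of $k$ differ by at most $2L+1$. As they are not exceptional, they have the same $j$. They also have the same type, given by the masses just before the absorption. Their values of $k$ are then more than $L$ apart, so there are at most three of them. The absorbed droplet can also be the second entry of a triple, so each absorption is charged at most six times, over all types together.

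Summing over $m,n\le M$ and using Lemma 10 and (11), we obtain (12). ∎

### 4.2. Heavy droplets

Let $g_M(t)=\sum_{n>M}nc_n^N(t)$, which is nondecreasing in $t$. Let $NB_{M'}(t)$ be the number of mergers up to time $t/\phi$ in which the heavier droplet has mass at least $M'$. The next estimate applies to droplets of every size.

**Proposition 11.** *There is a constant $C_1$, independent of $M$ and $M'$, such that for $M'=2^{l_0}>M$ and $t\le T$,*

$$
B_{M'}(t)\le C_1\int_0^tg_M(s)\,ds+\Delta^N_{M'},
$$

*where $\Delta^N_{M'}$ does not depend on $t$, and $\lim_{M'\to\infty}\limsup_{N\to\infty}\mathbb P(\Delta^N_{M'}>\delta)=0$ for every $\delta>0$.*

*Proof.* Say that a droplet is in *class* $l$ when its mass lies in $[2^l,2^{l+1})$. Only the classes $l_0\le l\le\log_2(N\bar m_N)$ matter. A droplet in class $l$ absorbs only droplets whose centers are within distance $a_l=2\varepsilon2^{(l+1)/d}$ of its own.

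*Step 1: a count that ignores the masses.* List the steps covering $[0,k_*+1)$ in order. For each $l$, group them into consecutive blocks of $b_l=\lceil1/(\phi l^2)\rceil$ steps, the last block being possibly shorter. The expected number of blocks is at most $Cl^2$.

For a block $\beta$, let $n(i,l,\beta)$ be the number of labels $j\ne i$ such that $X_j$ comes within distance $a_l$ of $X_i$ during $\beta$. Given the flow and $x_i$, this variable is binomial. By Lemma 4, its mean is at most

$$
\lambda_l=C_0\,\phi\,2^lb_l,\qquad C_0=2^{2d+1}\omega_d\rho_*.
$$

Note that $C_02^ll^{-2}\le\lambda_l\le C_02^l(l^{-2}+\phi)$.

A binomial variable $n$ with mean at most $\lambda_l$ satisfies $\mathbb E(n-3\lambda_l)_+\le\mathbb Ee^{n-3\lambda_l}\le e^{-\lambda_l}$. Therefore the total excess

$$
\Xi=\frac1N\sum_i\sum_{l\ge l_0}\sum_\beta\big(n(i,l,\beta)-3\lambda_l\big)_+
$$

satisfies

$$
\mathbb E\Xi\le C\sum_{l\ge l_0}l^2e^{-C_02^l/l^2}.
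$$

This tends to zero as $l_0\to\infty$, uniformly in $N$.

*Step 2: the blocks that matter.* Call $(i,l,\beta)$ *active* if droplet $i$ is in class $l$ at some time of $\beta\cap[0,t/\phi]$, including at an intermediate stage of simultaneous mergers. Then

$$
NB_{M'}(t)\le N\Xi+3\sum_{\text{active }(i,l,\beta)}\lambda_l.
$$

Let $w_{i,l}$ be the number of steps that begin by time $t/\phi$ with droplet $i$ in class $l$. The times at which $i$ is in class $l$ form an interval. Hence at most $w_{i,l}/b_l+2$ blocks are active for $(i,l)$, and none is active if $i$ is never in this class.

At most $N\bar m_N2^{-l}$ labels are ever in class $l$. Indeed, a droplet entering this class is either an initial droplet or the union of two droplets of mass less than $2^l$. In both cases, none of its initial constituents has previously belonged to a droplet of mass at least $2^l$. Different labels therefore enter the class with disjoint sets of constituents, each of total mass at least $2^l$.

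Since $g_M$ is nondecreasing and $2^{l_0}>M$,

$$
\sum_{i,l}2^lw_{i,l}\le N\sum_{0\le k\le t/\phi}\Lambda_k\,g_M(\phi(k+1)).
$$

Combining these bounds gives

$$
B_{M'}(t)\le\Xi+3C_0\phi\sum_{0\le k\le t/\phi}\Lambda_k\,g_M(\phi(k+1))+6C_0\bar m_N\Big(\sum_{l\ge l_0}l^{-2}+\phi\log_2(N\bar m_N)\Big). \tag{13}
$$

*Step 3: averaging in time.* By the ergodic theorem,

$$
\max_{k\le k_*}\ \phi\Big|\sum_{j\le k}(\Lambda_j-\mathbb E\Lambda_0)\Big|\to0\quad\text{almost surely}.
$$

The function $g_M$ is monotone and bounded by $\bar m_N$. Summation by parts therefore shows that the middle term of (13) equals

$$
3C_0\,\mathbb E\Lambda_0\int_0^tg_M\,ds+o_P(1).
$$

Since $\phi\log N\to0$ and $\bar m_N\to\bar m$, the other two terms of (13) have the property required of $\Delta^N_{M'}$. ∎

### 4.3. Proof of Theorem 1

The assertion about $\kappa$ is Proposition 7. By Lemma 12 in the Appendix, there is $\eta>0$ such that

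$$
\tau_M:=\sup_{t\le T}\sum_{n>M}nc_n(t)\le Ce^{-\eta M}. \tag{14}
$$

Set

$$
D_M(t)=\sum_{m\le M}m\,|c_m^N(t)-c_m(t)|.
$$

Mass is conserved both by the droplets and by $c$. Hence

$$
g_M\le D_M+\tau_M+o_P(1),\qquad \sum_mm\,|c_m^N-c_m|\le2D_M+2\tau_M+o_P(1). \tag{15}
$$

From now on, constants do not depend on $M$.

Split $U_M$ according to whether the heavier mass is less than $M'$ or at least $M'$. For the first part, use (11), $\sum_mc_m^N\le1$, and $K(m,n)\le2^d\kappa n$ for $m\le n$. For the second part, use Proposition 11. Letting $N\to\infty$ and then $M'\to\infty$, we get

$$
U_M(t)\le C\int_0^tg_M\,ds+o_P(1). \tag{16}
$$

For $m\le M$, let $\mathcal Q_m(c)$ be the right-hand side of (3) with the last sum restricted to $n\le M$. By (9) and (12),

$$
\sum_{m\le M}m\,\Big|c_m^N(t)-c_m^{N,\mathrm{in}}-\int_0^t\mathcal Q_m(c^N)\,ds\Big|\le10M\,U_M(t)+o_P(1).
$$

The same expression for the solution $c$ is at most $Ct\,\tau_M$.

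For $m,n\le M$ we have $(m+n)K(m,n)\le CMmn$. Consequently

$$
\sum_{m\le M}m\,|\mathcal Q_m(c^N)-\mathcal Q_m(c)|\le CM(\bar m_N+\bar m)\,D_M.
$$

Combine these estimates with (15), (16) and the law of large numbers for the initial masses. We obtain a constant $C_2$, independent of $M$, such that

$$
D_M(t)\le C_2M\int_0^t\big(D_M(s)+\tau_M\big)\,ds+o_P(1),\qquad t\le T. \tag{17}
$$

Let $h=\eta/(2C_2)$. Suppose that $t_0=0$, or that the convergence in Theorem 1 is known on $[0,t_0]$. Then $\int_0^{t_0}D_M\,ds=o_P(1)$ for every fixed $M$. Gronwall's lemma and (14) give, for $t_0\le t\le\min(t_0+h,T)$,

$$
D_M(t)\le C_2MT\tau_M\,e^{C_2Mh}+o_P(1)\le CMe^{-\eta M/2}+o_P(1).
$$

We insert this in (15), and let $N\to\infty$ and then $M\to\infty$. The convergence thus extends to $[0,\min(t_0+h,T)]$, and finitely many iterations cover $[0,T]$.

For the last assertion, we may assume $\int\psi=0$ and $|\psi|\le1$. Put $s=t/\phi-L$, which is positive for large $N$. By the convergence just proved and the continuity of $c$, only $o_P(1)\cdot N$ mergers occur in $(s,t/\phi]$. We may therefore select the droplets of mass $m$ at time $s$ rather than at time $t/\phi$.

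This selection is $\mathcal G_s$-measurable. Hypothesis 1(ii) and (D) then give

$$
\mathbb E\Big|\frac1N\sum_i\mathbf 1\{m_i(s)=m\}\,\psi(X_i(t/\phi))\Big|^2\le\frac1N+Ce^{-\gamma L}\to0.
$$

This completes the proof. ∎

## Appendix

Well-posedness of (3) for kernels of this growth is classical; see [10]. We include the short proof of the exponential bound used above.

**Lemma 12.** *Let $K$ be symmetric with $0\le K(m,n)\le\bar\kappa(m+n)$, and let $c(0)$ be a probability law on the positive integers with a finite exponential moment. Then (3) has a unique nonnegative mass-conserving solution. For every $T>0$, it satisfies (14) for some $\eta>0$.*

*Proof.* Consider first the finite system in which initial masses above $M$ are discarded and mergers producing a mass above $M$ are suppressed. It has a global nonnegative solution, whose mass is constant and at most $\bar m$. Let

$$
\zeta(t)=\zeta_0e^{-\bar\kappa(1+\bar m)t},\qquad 
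\chi(t)=\sum_m\big(e^{\zeta m}-1-\zeta m\big)c_m.
$$

A merger of masses $m$ and $n$ increases the weight in $\chi$ by $(e^{\zeta m}-1)(e^{\zeta n}-1)$. Hence

$$
\dot\chi\le\big(\bar\kappa(\chi+\zeta\bar m)+\dot\zeta\big)\sum_mm(e^{\zeta m}-1)c_m
=\bar\kappa(\chi-\zeta)\sum_mm(e^{\zeta m}-1)c_m.
$$

Since $\chi(0)=O(\zeta_0^2)$, we can choose $\zeta_0$, independently of $M$, so that $\chi(0)<\zeta(T)$. Then $\chi$ is nonincreasing on $[0,T]$, and $\sum_me^{\zeta(T)m}c_m$ is bounded uniformly in $M$ and $t\le T$.

By the Arzelà–Ascoli theorem, a subsequence converges to a mass-conserving solution of (3) with the same bound. This gives (14).

Finally, let $c'$ be another nonnegative mass-conserving solution with the same initial datum. The estimates of Section 4.3, with $c'$ in place of $c^N$, give (17) without the error term. The same iteration shows that $c'=c$. ∎
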